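\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\sm}{\setminus}
\newcommand{\bb}{\mathfrak b}
\title{Small diagonals and Koppelberg's cofinality problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove in ZFC that
(1) for every infinite compact Hausdorff space $X$, some sequence in $X^2\sm\Delta$ of length $\omega$ or $\omega_1$ converges to the diagonal $\Delta$;
(2) every infinite Boolean algebra is the union of a strictly increasing chain of subalgebras of length $\omega$ or $\omega_1$, which solves a problem posed by Koppelberg in 1977;
(3) every infinite compact Hausdorff space has coinitiality at most $\omega_1$.
We also show that
(4) if $\bb=\omega_1$, then every infinite compact space with a small diagonal contains a nontrivial convergent sequence;
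(5) whether (1) extends to countably compact spaces is independent of ZFC.
\end{abstract}

\maketitle

\section{Introduction}

Let $\kappa$ be an infinite regular cardinal. In the terminology of Hu\v sek \cite{H}, a space $X$ has a \emph{$\kappa$-accessible diagonal} if some $\kappa$-sequence in $X^2\sm\Delta$ converges to $\Delta$, in the sense that every neighborhood of $\Delta$ contains a tail of the sequence. A space whose diagonal is not $\omega_1$-accessible is said to have a \emph{small diagonal}.

Much work has gone into finding out how closely a compact space with a small diagonal must resemble a metrizable one. It is metrizable under CH (Hu\v sek \cite{H}, Juh\'asz and Szentmikl\'ossy \cite{JS}), under PFA (Dow and Pavlov \cite{DP}), and in a class of ccc extensions that includes the Cohen and random models (Dow and Hart \cite{DH2}). In ZFC such a space has countable tightness \cite{JS}, and Gruenhage \cite{Gr} proved that it is metrizable if it is metrizably fibered or perfectly normal. Dow and Hart \cite{DH1} showed that its ccc subspaces have countable $\pi$-weight, and that it has $G_\delta$-points if there is a Luzin set.

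These ZFC results leave a very basic question unanswered. An infinite compact metrizable space has an $\omega$-accessible diagonal. Is the same true of every infinite compact space with a small diagonal?

For zero-dimensional spaces, this is the Stone dual of an old problem in algebra. Koppelberg \cite{K} defined the \emph{cofinality} of an infinite Boolean algebra $B$ to be the least limit ordinal $\delta$ such that $B$ is the union of a strictly increasing $\delta$-sequence of subalgebras. She proved that the cofinality is at most $2^\omega$, and that it equals $\omega_1$ when $B$ is complete. She asked whether it can ever exceed $\omega_1$. Geschke \cite[Question 0.1]{Ge1} singles this out as the main open question of the subject, and extends the invariant to all compact spaces under the name \emph{coinitiality}. In \cite{Ge2} he notes that the Stone space of an algebra of cofinality greater than $\omega_1$ would be an Efimov space, and he shows under $\diamondsuit$ that uncountable coinitiality need not come from an uncountable dyadic family. The results of the previous paragraph imply the bound $\omega_1$, but only under additional set-theoretic hypotheses.

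We show that no such hypothesis is needed. Our results are the following.
\begin{enumerate}
\item Every infinite compact space has an $\omega$-accessible or an $\omega_1$-accessible diagonal (Theorem \ref{main}).
\item Every infinite Boolean algebra has cofinality $\omega$ or $\omega_1$ (Theorem \ref{BA}).
\item Every infinite compact space has coinitiality $\omega$ or $\omega_1$ (Theorem \ref{ci}).
\item If $\bb=\omega_1$, every infinite compact space with a small diagonal contains a nontrivial convergent sequence (Corollary \ref{bomega}).
\item The analogue of (1) for countably compact spaces is independent of ZFC (Theorem \ref{cc}).
\end{enumerate}
Statement (2) solves Koppelberg's problem, and (3) solves its extension to compact spaces. Statement (4) is a partial answer to \cite[Question 3.1(1)]{DH1}. Its hypothesis is weaker than the existence of a Luzin set.

Statements (1)--(4) rest on a structure theorem for compact spaces with a small diagonal, Theorem \ref{thin}. To prove it, we shrink a fixed countable family of compact sets $\omega_1$ times, selecting a pair of points at each step. Whenever two disjoint open sets separate the selected pair, one member of the family is pushed entirely into the first open set. This can happen to each member only once, so the pairs converge to the diagonal. The shrinking uses minimal usco maps, the classical set-valued form of irreducible maps. Irreducible maps were applied to small diagonals by Dow and Hart in their theorem on $\pi$-weight \cite{DH1}.

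Some related questions that we cannot answer are stated at the ends of Sections 4 and 5.

Throughout, ``space'' means regular $T_1$-space, and a \emph{nontrivial convergent sequence} is a one-to-one convergent $\omega$-sequence.

\section{Preliminaries}

The three lemmas of this section are standard. The first expresses inaccessibility of the diagonal as a compactness property of $X^2\sm\Delta$.

\begin{lemma}\label{acc}
For a compact space $X$ and an infinite regular cardinal $\kappa$, the following are equivalent:
\begin{enumerate}
\item[(a)] the diagonal of $X$ is not $\kappa$-accessible;
\item[(b)] for every sequence $\langle p_\alpha:\alpha<\kappa\rangle$ in $X^2\sm\Delta$, some compact $C\subset X^2\sm\Delta$ contains $p_\alpha$ for $\kappa$ many $\alpha$;
\item[(c)] for every such sequence there is $p\in X^2\sm\Delta$ each of whose neighborhoods contains $p_\alpha$ for $\kappa$ many $\alpha$;
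\item[(d)] every decreasing $\kappa$-sequence of nonempty relatively closed subsets of $X^2\sm\Delta$ has nonempty intersection.
\end{enumerate}
\end{lemma}

\begin{proof}
The compact subsets of $X^2\sm\Delta$ are exactly the complements of the open neighborhoods of $\Delta$. Since $\kappa$ is regular, (a) and (b) are therefore equivalent. Compactness of $C$ gives (b)$\Rightarrow$(c). For (c)$\Rightarrow$(d), choose $p_\alpha$ in the $\alpha$th closed set; the point $p$ given by (c) lies in all the sets. For (d)$\Rightarrow$(b), take $p\notin\Delta$ in the closure of every tail of the sequence, and let $C$ be a compact neighborhood of $p$ missing $\Delta$.
\end{proof}

A space is \emph{crowded} if it has no isolated points, and \emph{scattered} if it has no nonempty crowded subspace.

\begin{lemma}\label{seq}
Let $X$ be an infinite compact space.
\begin{enumerate}
\item[(a)] If $X$ contains a nontrivial convergent sequence, then its diagonal is $\omega$-accessible.
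\item[(b)] If $X$ contains no such sequence, then $X$ maps continuously onto $[0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $x_n\to x$ and $x_n\ne x$ for all $n$, then the pairs $(x_n,x)$ converge to $\Delta$.

(b) Every non-scattered compact space maps onto $[0,1]$ (see \cite[\S8.5]{Se}), so suppose that $X$ is scattered. Its derived set is nonempty, and so has an isolated point $x$. Let $N$ be a closed neighborhood of $x$ containing no other point of the derived set. Then $N$ is infinite, and every one-to-one sequence in $N$ converges to $x$.
\end{proof}

Let $T$ be a space and $Z$ a compact space. An \emph{usco} from $T$ to $Z$ is a closed set $\Phi\subset T\times Z$ all of whose \emph{values}
\[
\Phi(t)=\{z:(t,z)\in\Phi\}\qquad(t\in T)
\]
are nonempty. In other words, $\Phi$ is the graph of an upper semicontinuous map with nonempty compact values. An usco is \emph{minimal} if no proper subset of it is an usco from $T$ to $Z$.

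\begin{lemma}\label{usco}
Let $\Phi$ be an usco from $T$ to a compact space $Z$.
\begin{enumerate}
\item[(a)] The map $t\mapsto\Phi(t)^2$ is an usco from $T$ to $Z^2$. If $C\subset Z^2$ is closed, then $\{t:\Phi(t)^2\cap C\ne\emptyset\}$ is closed in $T$.
\item[(b)] The intersection of a nonempty chain of uscos from $T$ to $Z$ is an usco. In particular, $\Phi$ contains a minimal usco.
\item[(c)] If $\Phi$ is minimal and an open set $O\subset Z$ meets some value of $\Phi$, then $O$ contains some value of $\Phi$.
\item[(d)] If $t_n\to t$, $z_n\in\Phi(t_n)$ and $\Phi(t)=\{z\}$, then $z_n\to z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The set $\{(t,z,z'):z,z'\in\Phi(t)\}$ is closed, and the projection $T\times Z^2\to T$ is a closed map.

(b) The intersection is closed, and its values are nonempty by compactness. Zorn's lemma gives the second assertion.

(c) The set $\Phi\sm(T\times O)$ is a proper closed subset of $\Phi$, so one of its values is empty.

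(d) Since $\Phi$ is closed, $z$ is the only possible cluster point of the $z_n$. Since $Z$ is compact, the sequence converges to $z$.
\end{proof}

\section{Compact spaces with a small diagonal}

Let $Q$ be the set of rationals in $[0,1]$, and let $X$ be a compact space. A \emph{system} in $X$ is a pair $(\tau,\Phi)$ such that
\begin{itemize}
\item $\tau$ is a crowded, second countable, regular $T_1$ (hence metrizable) topology on $Q$, and
\item $\Phi$ is an usco from $(Q,\tau)$ to $X$.
\end{itemize}
A system $(\tau',\Phi')$ \emph{refines} $(\tau,\Phi)$ if $\tau'\supset\tau$ and $\Phi'\subset\Phi$. For compact $C\subset X^2\sm\Delta$, put
\[
S(\Phi,C)=\{q\in Q:\Phi(q)^2\cap C\ne\emptyset\}.
\]
This set is $\tau$-closed by Lemma \ref{usco}(a). We call $(\tau,\Phi)$ \emph{thin} if $S(\Phi,C)$ is $\tau$-scattered for every compact $C\subset X^2\sm\Delta$. Informally, the values of a thin system cannot be split uniformly over any crowded set of indices.

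\begin{theorem}\label{thin}
In a compact space with a small diagonal, every system has a thin refinement.
\end{theorem}

The proof is a recursion of length $\omega_1$. We treat its limit and successor steps first.

\begin{lemma}\label{limit}
Let $\lambda$ be a countable limit ordinal, and let $(\tau_\alpha,\Phi_\alpha)$, $\alpha<\lambda$, be systems in a compact space $X$, each refining the earlier ones. Then these systems have a common refinement.
\end{lemma}

\begin{proof}
The family $\bigcup_{\alpha<\lambda}\tau_\alpha$ is a base for a topology $\tau$ on $Q$. As the supremum of countably many second countable regular $T_1$ topologies, $\tau$ has these properties too. No member of the base is a singleton, so $\tau$ is crowded. Each $\Phi_\alpha$ is an usco from $(Q,\tau)$ to $X$. By Lemma \ref{usco}(b), so is $\Phi=\bigcap_{\alpha<\lambda}\Phi_\alpha$.
\end{proof}

\begin{lemma}\label{step}
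Let $(\tau,\Phi)$ be a system in a compact space $X$, and suppose that it is not thin. Then there are a refinement $(\tau',\Phi')$ and a pair $(x,y)\in X^2\sm\Delta$ with the following property:
\begin{itemize}
\item[$(*)$] for all open sets $U\ni x$ and $V\ni y$, there is $q\in Q$ such that $\Phi'(q)\subset U$ and $\Phi(q)\cap V\ne\emptyset$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a compact $C\subset X^2\sm\Delta$ such that $S(\Phi,C)$ has a nonempty $\tau$-crowded subset, and let $T$ be the $\tau$-closure of that subset. Then $T$ is nonempty, closed and crowded, and $T\subset S(\Phi,C)$. Hence
\[
q\mapsto\Phi(q)^2\cap C\qquad(q\in T)
\]
is an usco from $T$ to $X^2$. Let $\Psi$ be a minimal usco contained in it.

Let $\tau'$ be the topology generated by $\tau\cup\{T\}$. Then $(Q,\tau')$ is the topological sum of the subspaces $T$ and $Q\sm T$ of $(Q,\tau)$. The first is crowded by its choice, and the second is crowded because it is open. So $\tau'$ is crowded, second countable, regular and $T_1$. Let $\pi:X^2\to X$ be the first projection, and define
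\[
\Phi'(q)=\begin{cases}\pi[\Psi(q)]&\text{if }q\in T,\\ \Phi(q)&\text{if }q\notin T.\end{cases}
\]
The part of $\Phi'$ over $T$ is the image of $\Psi$ under the closed map $T\times X\times X\to T\times X$ that forgets the last coordinate. Since $T$ is $\tau'$-clopen, $\Phi'$ is an usco from $(Q,\tau')$ to $X$. Clearly $\Phi'\subset\Phi$.

Let $(x,y)$ be any point of any value of $\Psi$. It belongs to $C$, so $x\ne y$. Given open sets $U\ni x$ and $V\ni y$, Lemma \ref{usco}(c) provides $q\in T$ with $\Psi(q)\subset U\times V$. Then $\Phi'(q)\subset U$. Also, the second coordinate of any point of $\Psi(q)$ belongs to $\Phi(q)\cap V$. This proves $(*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thin}]
Let $X$ be compact, and suppose that the system $(\tau_0,\Phi_0)$ in $X$ has no thin refinement. We show that the diagonal of $X$ is $\omega_1$-accessible.

Construct systems $(\tau_\alpha,\Phi_\alpha)$, $\alpha<\omega_1$, each refining the earlier ones. At limit stages use Lemma \ref{limit}. Since $(\tau_\alpha,\Phi_\alpha)$ is not thin, Lemma \ref{step} applies to it. Let $(\tau_{\alpha+1},\Phi_{\alpha+1})$ and $(x_\alpha,y_\alpha)\in X^2\sm\Delta$ be the refinement and the pair it provides.

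\smallskip
\emph{Claim. If $U$ and $V$ are disjoint open subsets of $X$, then the set
\[
A=\{\alpha<\omega_1:x_\alpha\in U\text{ and }y_\alpha\in V\}
\]
is countable.}

\smallskip
\emph{Proof of Claim.} For each $\alpha\in A$, use $(*)$ to choose $q_\alpha\in Q$ such that
\[
\Phi_{\alpha+1}(q_\alpha)\subset U\qquad\text{and}\qquad\Phi_\alpha(q_\alpha)\cap V\ne\emptyset.
\]
If $\alpha<\beta$ both belong to $A$, then $\Phi_\beta(q_\alpha)\subset\Phi_{\alpha+1}(q_\alpha)\subset U$. So $\Phi_\beta(q_\alpha)$ misses $V$, whereas $\Phi_\beta(q_\beta)$ meets $V$. Thus $q_\alpha\ne q_\beta$, and $\alpha\mapsto q_\alpha$ is a one-to-one map from $A$ into $Q$. This proves the Claim.

\smallskip
Every compact subset of $X^2\sm\Delta$ is covered by finitely many sets $U\times V$ with $U$ and $V$ disjoint and open. By the Claim, it contains $(x_\alpha,y_\alpha)$ for only countably many $\alpha$. By Lemma \ref{acc}(b), the diagonal of $X$ is $\omega_1$-accessible.
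\end{proof}

\section{General compact spaces}

We now come to the main theorem.

\begin{theorem}\label{main}
Every infinite compact space has an $\omega$-accessible or an $\omega_1$-accessible diagonal.
\end{theorem}

The next two lemmas show that a counterexample both would and would not carry a thin system whose values all have more than one point.

\begin{lemma}\label{exists}
Let $X$ be an infinite compact space that has a small diagonal and contains no nontrivial convergent sequence. Then there is a thin system in $X$ whose values are pairwise disjoint and have at least two points each.
\end{lemma}

\begin{proof}
By Lemma \ref{seq}(b) there is a continuous surjection $f:X\to[0,1]$. The usual topology on $Q$ and the map $q\mapsto f^{-1}(q)$ form a system with pairwise disjoint values. By Theorem \ref{thin} it has a thin refinement $(\tau,\Phi)$, whose values are still pairwise disjoint.

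Fix $q\in Q$. As $\tau$ is crowded and metrizable, there are distinct points $q_n$ converging to $q$ in $\tau$. Choose $x_n\in\Phi(q_n)$. The $x_n$ are distinct, so they do not converge. By Lemma \ref{usco}(d), $\Phi(q)$ is not a singleton.
\end{proof}

\begin{lemma}\label{thick}
Let $X$ be a compact space whose diagonal is neither $\omega$-accessible nor $\omega_1$-accessible. If every value of a system $(\tau,\Phi)$ in $X$ has at least two points, then $(\tau,\Phi)$ is not thin.
\end{lemma}

\begin{proof}
Give $Q$ the topology $\tau$ and put $Y=X^2\sm\Delta$. For $D\subset Q\times Y$, write $D(q)=\{p:(q,p)\in D\}$. Call $D$ \emph{full} if it is closed in $Q\times Y$ and $D(q)\ne\emptyset$ for all $q\in Q$.

We use a variant of the Cantor--Bendixson derivative. For closed $D\subset Q\times Y$, let $D'$ consist of those $(q,p)\in D$ each of whose neighborhoods contains a point $(r,p')\in D$ with $r\ne q$.

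\smallskip
\emph{Claim. If $D$ is full, then so is $D'$.}

\smallskip
\emph{Proof of Claim.} If $(q,p)\in D\sm D'$, then $(q,p)$ has an open neighborhood $N$ with $N\cap D\subset\{q\}\times Y$. This $N$ misses $D'$. Hence $D'$ is closed.

Given $q\in Q$, choose $q_n\to q$ with $q_n\ne q$, and choose $p_n\in D(q_n)$. By Lemma \ref{acc}(c) with $\kappa=\omega$, the sequence $\langle p_n\rangle$ has a cluster point $p\in Y$. Every neighborhood of $(q,p)$ contains $(q_n,p_n)$ for infinitely many $n$. Therefore $(q,p)\in D'$, and the Claim is proved.

\smallskip
Now define a decreasing sequence $\langle D_\alpha:\alpha\le\omega_1\rangle$ by
\[
D_0=\{(q,p)\in Q\times Y:p\in\Phi(q)^2\},\qquad D_{\alpha+1}=D_\alpha',\qquad D_\lambda=\bigcap_{\alpha<\lambda}D_\alpha
\]
for limit ordinals $\lambda$. By induction, every $D_\alpha$ is full. For $\alpha=0$ this holds because no $\Phi(q)$ is a singleton, and at successors it is the Claim. At a limit $\lambda\le\omega_1$, apply Lemma \ref{acc}(d) to the sets $D_\alpha(q)$, with $\alpha$ running through a cofinal subset of $\lambda$ of order type $\omega$ or $\omega_1$.

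Pick $(q_0,p_0)\in D_{\omega_1}$. Let $O$ be an open neighborhood of $p_0$ whose closure $C$ in $X^2$ misses $\Delta$. For $\alpha<\omega_1$ put
\[
S_\alpha=\{q\in Q:D_\alpha(q)\cap O\ne\emptyset\}.
\]
These sets decrease, they all contain $q_0$, and $S_0\subset S(\Phi,C)$. Since $Q$ is countable, $S_\alpha=S_{\alpha+1}$ for some $\alpha<\omega_1$.

We check that this $S_\alpha$ is crowded. Let $q\in S_\alpha=S_{\alpha+1}$, and let $W$ be a neighborhood of $q$. There is $p\in O$ with $(q,p)\in D_\alpha'$, so $W\times O$ contains a point $(r,p')\in D_\alpha$ with $r\ne q$. Then $r\in W\cap S_\alpha$, as required. Thus $S(\Phi,C)$ is not scattered.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $X$ is infinite and compact, and that its diagonal is neither $\omega$-accessible nor $\omega_1$-accessible. By Lemma \ref{seq}(a), $X$ contains no nontrivial convergent sequence. Lemma \ref{exists} then yields a thin system all of whose values have at least two points. This contradicts Lemma \ref{thick}.
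\end{proof}

Recall that a space is \emph{initially $\omega_1$-compact} if each of its open covers of size at most $\omega_1$ has a finite subcover. If $X^2\sm\Delta$ has this property, then Lemma \ref{acc}(d) holds for both $\kappa=\omega$ and $\kappa=\omega_1$. So we obtain:

\begin{corollary}
If $X$ is compact and $X^2\sm\Delta$ is initially $\omega_1$-compact, then $X$ is finite.
\end{corollary}

\begin{remark}
Neither length can be dropped from Theorem \ref{main}. Compact metrizable spaces have small diagonals. On the other hand, the diagonal of $\beta\omega$ is not $\omega$-accessible, because $\mathcal P(\omega)$ has uncountable cofinality \cite{K}; see the proof of Theorem \ref{BA} below.
\end{remark}

\section{Boolean algebras and inverse limits}

The solution of Koppelberg's problem now follows by Stone duality.

\begin{theorem}\label{BA}
Every infinite Boolean algebra is the union of a strictly increasing chain of subalgebras of length $\omega$ or $\omega_1$.
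\end{theorem}

\begin{proof}
Identify the algebra $B$ with the algebra of clopen subsets of its Stone space $X$. By Theorem \ref{main}, for some $\kappa\in\{\omega,\omega_1\}$ there is a sequence $\langle(x_\alpha,y_\alpha):\alpha<\kappa\rangle$ in $X^2\sm\Delta$ converging to $\Delta$. Put
\[
B_\alpha=\{b\in B:\text{for all }\beta\ge\alpha,\ x_\beta\in b\text{ if and only if }y_\beta\in b\}.
\]
These sets form an increasing chain of subalgebras. Each is proper, since some clopen set separates $x_\alpha$ from $y_\alpha$. Their union is $B$, since $b^2\cup(X\sm b)^2$ is a neighborhood of $\Delta$ for every $b\in B$. The chain is therefore not eventually constant, and it has a strictly increasing cofinal subchain of length $\kappa$.
\end{proof}

Conversely, suppose that $B$ is the union of a strictly increasing $\kappa$-chain of subalgebras $B_\alpha$, with $\kappa$ regular. Choose distinct ultrafilters $x_\alpha,y_\alpha$ that agree on $B_\alpha$. Then the pairs $(x_\alpha,y_\alpha)$ converge to $\Delta$. So Theorem \ref{BA} is equivalent to the zero-dimensional case of Theorem \ref{main}.

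Schachermayer \cite{Sc} showed that an algebra of countable cofinality has neither the Grothendieck property nor the Nikodym property. Hence we can determine the cofinality of all algebras with either property.

\begin{corollary}
An infinite Boolean algebra with the Grothendieck property or the Nikodym property has cofinality exactly $\omega_1$.
\end{corollary}

For general compact spaces, chains of subalgebras are replaced by well-ordered inverse systems whose bonding maps are onto but not one-to-one. The least limit length of such a system with limit $X$ is the coinitiality of $X$ \cite{Ge1}. The countable case in the next proof is close to Geschke's characterization of countable coinitiality.

\begin{theorem}\label{ci}
Let $X$ be an infinite compact space. For some $\kappa\in\{\omega,\omega_1\}$, there is a strictly decreasing sequence $\langle R_\alpha:\alpha<\kappa\rangle$ of closed equivalence relations on $X$ with intersection $\Delta$. Consequently, $X$ has coinitiality at most $\omega_1$, and $C(X)$ is the closure of the union of a strictly increasing $\kappa$-chain of closed unital $*$-subalgebras.
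\end{theorem}

\begin{proof}
It suffices to find a decreasing sequence with intersection $\Delta$ in which every $R_\alpha\ne\Delta$, since we can then pass to a cofinal subsequence. By Theorem \ref{main}, one of the following cases occurs.

\emph{Case 1. $X$ contains a nontrivial convergent sequence $z_k\to z$.} Let $R_n$ be the relation whose only nontrivial class is $\{z\}\cup\{z_k:k\ge n\}$.

\emph{Case 2. $X$ contains no such sequence, but some sequence $\langle(x_k,y_k):k<\omega\rangle$ in $X^2\sm\Delta$ converges to $\Delta$.} If a point belonged to $\{x_k,y_k\}$ for infinitely many $k$, its partners would converge to it, giving a nontrivial convergent sequence. So, after passing to a subsequence, we may assume that the sets $\{x_k,y_k\}$ are pairwise disjoint. Then
\[
R_n=\Delta\cup\{(x_k,y_k):k\ge n\}\cup\{(y_k,x_k):k\ge n\}
\]
is an equivalence relation. It is closed because the pairs have no cluster point off $\Delta$. Clearly $\bigcap_nR_n=\Delta$.

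\emph{Case 3. Some sequence $\langle(x_\alpha,y_\alpha):\alpha<\omega_1\rangle$ in $X^2\sm\Delta$ converges to $\Delta$.} Put
\begin{align*}
A_\alpha&=\{f\in C(X):f(x_\beta)=f(y_\beta)\text{ for all }\beta\ge\alpha\},\\
R_\alpha&=\{(x,y)\in X^2:f(x)=f(y)\text{ for all }f\in A_\alpha\}.
\end{align*}
Then $(x_\alpha,y_\alpha)\in R_\alpha\sm\Delta$. For $f\in C(X)$, the set $\{(x,y):f(x)=f(y)\}$ is a $G_\delta$ containing $\Delta$, so it contains a tail of the sequence. Thus $\bigcup_\alpha A_\alpha=C(X)$, and $\bigcap_\alpha R_\alpha=\Delta$.

In all three cases, the quotients $X/R_\alpha$ are compact Hausdorff. The natural map from $X$ to their inverse limit is a continuous bijection, hence a homeomorphism. The corresponding subalgebras $C(X/R_\alpha)$ of $C(X)$ have dense union by the Stone--Weierstrass theorem.
\end{proof}

Cofinalities of $C^*$-algebras and Banach spaces are also considered in \cite{Ge1}. Our method does not seem to reach the following two questions.

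\medskip
I. Is every infinite-dimensional $C^*$-algebra the closure of the union of a strictly increasing chain of $C^*$-subalgebras of length $\omega$ or $\omega_1$?

\smallskip
II. Is the corresponding statement true for infinite-dimensional Banach spaces and their closed subspaces?

\section{Compact spaces without convergent sequences}

Theorem \ref{main} produces a sequence of pairs converging to the diagonal. Dow and Hart \cite{DH1} asked whether an infinite compact space with a small diagonal must even contain a nontrivial convergent sequence of points. Theorem \ref{thin} gives information on this too. As usual, $\bb$ is the least size of a subset of $\omega^\omega$ that is unbounded under eventual domination. It is a regular uncountable cardinal.

\begin{theorem}\label{bthm}
If an infinite compact space contains no nontrivial convergent sequence, then its diagonal is $\omega_1$-accessible or $\bb$-accessible.
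\end{theorem}

\begin{proof}
Suppose that $X$ is a counterexample. Let $(\tau,\Phi)$ be a thin system with pairwise disjoint values, as given by Lemma \ref{exists}. The space $(Q,\tau)$ is countable, crowded and metrizable. By Sierpi\'nski's characterization of the rationals, we may regard it as a dense subspace of the Cantor set $K$. Then $K\sm Q$ is homeomorphic to $\omega^\omega$.

We use Rothberger's classical construction of a concentrated set. Take an unbounded $\bb$-sequence in $\omega^\omega$ that is increasing under eventual domination. Compact subsets of $\omega^\omega$ are bounded, so each contains fewer than $\bb$ terms of the sequence. This gives a set $R\subset K\sm Q$ of size $\bb$ that meets every compact subset of $K\sm Q$ in fewer than $\bb$ points.

Let $G$ be the closure of $\Phi$ in $K\times X$. Its projection to $K$ is closed and dense, so $G$ is an usco from $K$ to $X$. Since $\Phi$ is closed in $Q\times X$, we have $G(q)=\Phi(q)$ for $q\in Q$.

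For $z\in R$, choose distinct $q_n\in Q$ converging to $z$, and choose $x_n\in\Phi(q_n)$. The $x_n$ are distinct and so do not converge. By Lemma \ref{usco}(d), $G(z)$ is not a singleton. Pick $p_z\in G(z)^2\sm\Delta$. By Lemma \ref{acc}(b) with $\kappa=\bb$, there is a compact $C\subset X^2\sm\Delta$ such that $R'=\{z\in R:p_z\in C\}$ has size $\bb$.

Let $P$ be the set of points of $K$ all of whose neighborhoods contain $\bb$ points of $R'$. Since $K$ is second countable, $|R'\sm P|<\bb$. It follows that $P$ is nonempty, closed and crowded. As $P$ lies in the closure of $R'$, Lemma \ref{usco}(a) shows that $G(w)^2\cap C\ne\emptyset$ for all $w\in P$. In particular, $P\cap Q\subset S(\Phi,C)$.

If a clopen set $W\subset K$ meets $P$, then $P\cap W$ is a compact set containing $\bb$ points of $R$, so it meets $Q$. Hence $P\cap Q$ is dense in $P$. It is therefore a nonempty crowded subset of $S(\Phi,C)$, which contradicts thinness.
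\end{proof}

\begin{corollary}\label{bomega}
If $\bb=\omega_1$, then every infinite compact space with a small diagonal contains a nontrivial convergent sequence.
\end{corollary}

A Luzin set of size $\omega_1$ is nonmeager, so the existence of a Luzin set implies $\bb=\omega_1$. From a Luzin set, Dow and Hart \cite{DH1} obtain the stronger conclusion that there are $G_\delta$-points. So we ask:

\medskip
III. If $\bb=\omega_1$, does every nonempty compact space with a small diagonal have a $G_\delta$-point?

\section{Countably compact spaces}

Our construction of minimal uscos uses compactness in an essential way. We finish by showing that Theorem \ref{main} cannot be extended in ZFC to countably compact spaces, or even to initially $\omega_1$-compact ones. Both halves of the proof rely on Section 4 of Gruenhage's paper \cite{Gr}.

\begin{theorem}\label{cc}
The statement ``every infinite countably compact space has an $\omega$-accessible or an $\omega_1$-accessible diagonal'' is independent of ZFC. It can fail for an initially $\omega_1$-compact space.
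\end{theorem}

\begin{proof}
By \cite[Theorem 4.2]{Gr}, which uses a model of Eisworth and Nyikos \cite{EN}, it is consistent that every countably compact space with a small diagonal is metrizable. The statement holds in that model, because an infinite compact metrizable space contains a nontrivial convergent sequence.

For the other direction, let $V$ satisfy GCH, and let $g:\omega_2\times\omega_2\to2$ be generic for the poset of finite partial functions. In $V[g]$ we have $2^{\omega_1}=\omega_2$. Define $x_\alpha\in2^{\omega_2}$ by $x_\alpha(\gamma)=g(\alpha,\gamma)$, and write $V_\gamma=V[g\restriction(\omega_2\times\gamma)]$. By the countable chain condition, every countable sequence of ordinals belongs to $V_\gamma$ for some $\gamma<\omega_2$. Genericity then gives the following two facts.
\begin{itemize}
\item For every infinite $I\subset\omega_2$ there is $\gamma<\omega_2$ such that the restrictions of the $x_\alpha$, $\alpha\in I$, are dense in $2^{\omega_2\sm\gamma}$.
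\item Any two distinct $x_\alpha$ differ somewhere on each interval $[\gamma,\gamma+\omega)$.
\end{itemize}
These imply the hypotheses of \cite[Theorem 4.3]{Gr}. The proof of that theorem produces points $z_\alpha\in2^{\omega_2}$, with $z_\alpha$ equal to $x_\alpha$ on a final segment of $\omega_2$, such that $Z=\{z_\alpha:\alpha<\omega_2\}$ is initially $\omega_1$-compact and has a small diagonal. It remains to see that the diagonal of $Z$ is not $\omega$-accessible.

Consider pairs $(z_{\alpha_n},z_{\beta_n})$, $n<\omega$, with $\alpha_n\ne\beta_n$. If some pair occurs infinitely often, the sequence does not converge to $\Delta$. So assume that each pair occurs only finitely often. Choose $\gamma<\omega_2$ so large that $\langle(\alpha_n,\beta_n):n<\omega\rangle\in V_\gamma$, and that $z_\xi(\gamma)=x_\xi(\gamma)$ whenever $\xi$ is one of the $\alpha_n$ or $\beta_n$.

The function $\xi\mapsto g(\xi,\gamma)$ is generic over $V_\gamma$. Given a finite condition on this function, for all large $n$ at least one of $\alpha_n,\beta_n$ lies outside its domain. Hence $g(\alpha_n,\gamma)\ne g(\beta_n,\gamma)$ for infinitely many $n$. Thus the neighborhood $\{(u,v)\in Z^2:u(\gamma)=v(\gamma)\}$ of $\Delta$ omits infinitely many terms of the sequence.
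\end{proof}

\end{document}
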